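\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sA}{\mathscr{A}}

\title[Unbounded savings in diameter free estimates]{Unbounded savings in diameter free mean value estimates for rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a rational function $\psi$ and a finite set $A$ of complex numbers, let $E_{s,2}(A)$ count the solutions in $A$ of
\[ \sum_{i=1}^{s}(x_i-x_{i+s})=\sum_{i=1}^{s}(\psi(x_i)-\psi(x_{i+s}))=0. \]
We prove that if $\psi$ is not a polynomial, then $E_{s,2}(A)\ll |A|^{2s-\kappa}$ with $\kappa\gg\log\log s/\log\log\log s$, uniformly in $A$ and in the coefficients of $\psi$. For polynomials $\kappa$ must stay bounded, and methods based on convexity stop at $\kappa=3$. Our rate of growth is optimal, apart from the triple logarithm, for $\psi(x)=1/x$ and for the additive energies of subsets of a circle. For sets of rationals we obtain $\kappa\gg\log s/\log\log s$, so the real and rational problems have different answers. We also show that if $|A+A|\le K|A|$, then the second equation alone has at most $(2K)^{C}|A|^{s+\epsilon}$ solutions, where $C$ depends only on $s$, $\epsilon$ and the degree of $\psi$.
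\end{abstract}

\maketitle

\section{Introduction}

Fix a natural number $s$, a rational function $\psi\in\CC(x)$ of degree $d\ge1$, and a finite, non-empty set $A\subseteq\CC$ containing no pole of $\psi$. Our subject is the number $E_{s,2}(A)$ of solutions of
\begin{equation}\label{sys}
\sum_{i=1}^{s}(x_i-x_{i+s})=\sum_{i=1}^{s}(\psi(x_i)-\psi(x_{i+s}))=0
\end{equation}
with all variables in $A$. We seek estimates $E_{s,2}(A)\ll|A|^{2s-\kappa}$ which involve nothing about $A$ except its cardinality, and we call $\kappa$ the \emph{saving}. If $\psi$ is a polynomial, the sets $\{1,\dots,N\}$ show that the saving cannot exceed $d(d+1)/2$, however large $s$ may be. Our main result says that there is no such ceiling for any other rational function.

\begin{theorem}\label{main}
Suppose that $\psi$ is not a polynomial, and let $s\ge100$. Then
\[ E_{s,2}(A)\ll_{d,s}|A|^{2s-\kappa},\qquad \kappa=c_d\,\frac{\log\log s}{\log\log\log s}, \]
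where $c_d>0$ depends only on $d$.
\end{theorem}

For a finite subset $S$ of an abelian group, let $sS$ be its $s$-fold sumset, and let $E_s(S)$ count the solutions of $z_1+\dots+z_s=z_{s+1}+\dots+z_{2s}$ in $S$. Thus $E_{s,2}(A)=E_s(\sA)$, where
\[ \sA=\{(a,\psi(a)) : a\in A\}. \]
On the circle $|z-z_0|=R$ we have $\bar z=\bar z_0+R^2/(z-z_0)$, and so Theorem \ref{main} contains the following statement.

\begin{corollary}\label{circle}
There is an absolute constant $c>0$ such that every finite subset $S$ of a circle in $\mathbb{R}^2$ satisfies
\[ E_s(S)\ll_s|S|^{2s-c\log\log s/\log\log\log s}\qquad(s\ge100). \]
\end{corollary}

The first estimates of this kind came from the Szemer\'edi--Trotter theorem. For $s=3$, Bombieri and Bourgain \cite{BB} obtained the saving $5/2$ on the circle, and Bourgain and Demeter \cite{BD} obtained $5/2-\epsilon$ on the parabola. Mudgal \cite{Mu} studied \eqref{sys} for real polynomials, and for a class of convex functions including $1/x$, and reached $3-O(2^{-s})$. Cushman, Demeter and Wu \cite{CDW} have since proved the saving $3-\epsilon$ at $s=3$ for every strictly convex curve, settling the conjecture which motivated \cite{Mu}. The parabola shows that convexity can give no more than $3$. For the set of all lattice points on a circle centred at the origin, Xie and Zhang \cite{XZ} obtain $3+\delta$ when $s\ge4$, with an absolute constant $\delta>0$; much more is known for typical radii \cite{BB}. We are not aware of a published saving larger than $3$ which is valid for all finite subsets of a given algebraic plane curve.

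The slow growth of $\kappa$ in Theorem \ref{main} is a feature of the problem. Recall that
\begin{equation}\label{cs}
E_s(S)\,|sS|\ge|S|^{2s}
\end{equation}
by the Cauchy--Schwarz inequality. Hence the next result shows that, for Laurent polynomials with a pole at $0$ and for the circle, the best possible saving is $(\log\log s)^{1+o(1)}$.

\begin{theorem}\label{sharp}
Let $s\ge100$, and let $\psi(x)=\sum_{|j|\le d}\alpha_jx^j$. There are arbitrarily large finite sets $A\subseteq\mathbb{R}\setminus\{0\}$ with
\[ |s\sA|\le|A|^{O_d(\log\log s)}. \]
There are also arbitrarily large finite subsets $S$ of the unit circle with $|sS|\le|S|^{O(\log\log s)}$.
\end{theorem}

These sets live in number fields of large degree. They are built by the method that was used to disprove the unit distance conjecture \cite{OAI,ABG,Sa} and the sum-product conjecture over the reals \cite{BSSZ}. The large degree cannot be avoided. Define the \emph{rank} of a set of complex numbers to be the dimension of its linear span over $\Q$.

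\begin{theorem}\label{rational}
Suppose that $\psi$ is not a polynomial, that $A$ has rank at most $r$, and that $s\ge100$. Then
\[ E_{s,2}(A)\ll_{d,r,s}|A|^{2s-c_d\log s/\log\log s}. \]
\end{theorem}

In particular, when $\psi(x)=1/x$ and $s$ is large, the optimal exponent for sets of rationals differs from that for sets of reals. On the parabola, the two exponents agree.

Since $|s\sA|\le|sA|\,|s\psi(A)|$, Theorem \ref{main} and \eqref{cs} give
\begin{equation}\label{expand}
\max\{|sA|,|s\psi(A)|\}\gg_{d,s}|A|^{\kappa/2}.
\end{equation}
This is an analogue of the many-fold sum-product theorem of Bourgain and Chang \cite{BC}, which corresponds to $\psi(x)=\log x$. The extensions of that theorem to complex numbers and to other algebraic groups \cite{Mu2,HMS} use Diophantine finiteness theorems in a group other than the additive group, and no such group is present in \eqref{expand}. For convex functions, the Szemer\'edi--Trotter theorem leads to the exponent $3/2$ in problems of this type; see \cite{KR} for recent work beyond that exponent.

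When $A$ has few sums, our method gives the diagonal exponent for every $s$, even after the linear equation is dropped.

\begin{theorem}\label{few}
Suppose that $\psi$ is not a polynomial, and that $|A+A|\le K|A|$ with $K\ge2$. Then for all $s\ge1$ and $\eta>0$, the equation
\begin{equation}\label{one}
\psi(x_1)+\dots+\psi(x_s)=\psi(x_{s+1})+\dots+\psi(x_{2s})
\end{equation}
has at most $K^{C}|A|^{s+\eta}$ solutions in $A$, where $C=C(d,s,\eta)$.
\end{theorem}

For $\psi(x)=1/x$ and $A=\{1,\dots,N\}$ this is a lemma of Karatsuba \cite{Ka}, which Bourgain and Garaev \cite{BGar} extended to shifted intervals. For general sets with few sums, the higher convexity estimates of \cite{HRR,BHR} apply to many more functions, but their savings are logarithmic in $s$.

We now indicate how the proofs go. After specialising, $A$ lies in a number field, over which we have no control. Karatsuba's argument rests on the fact that a prime cannot divide exactly one of the variables in \eqref{one}. To exploit this for an arbitrary set, we pass to a subset which maximises a suitable product of energies, and proceed in three steps.
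\begin{enumerate}
\item A Fourier argument shows that, at each place $v$, almost all elements of the subset have nearly the same absolute value.
\item We replace the graph of $\psi$ by an auxiliary curve of controlled height on which the relevant additive relations persist. Unless the heights of the elements are bounded, many of them are then close to a pole of this curve at some place where few others are. An inequality of Chang \cite{Ch1} shows that this contradicts maximality.
\item A set of bounded height and rank $r$ has at most $e^{O(r)}$ elements. The rank is controlled by the theorem of Gowers, Green, Manners and Tao \cite{GGMT}.
\end{enumerate}
Valuations play a related part in \cite{BC,Ch1,PZ}, and divisibility in number fields was applied to sets with few sums by Chang \cite{Ch2}.

Theorem \ref{rational} also yields a discrete restriction estimate, valid in particular for all eigenfunctions of the Laplacian on the square two-dimensional torus.

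\begin{corollary}\label{restr}
Let $S\subseteq\mathbb{Z}^2$ lie on a circle, and let $s\ge100$. For all complex numbers $\mathfrak{a}_{\bm n}$,
\[ \int_{[0,1)^2}\Big|\sum_{\bm n\in S}\mathfrak{a}_{\bm n}e^{2\pi i\bm n\cdot\bm\alpha}\Big|^{2s}d\bm\alpha\ll_s|S|^{s-c\log s/\log\log s}\Big(\sum_{\bm n\in S}|\mathfrak{a}_{\bm n}|^2\Big)^{s}, \]
where $c>0$ is absolute.
\end{corollary}

We leave two matters unresolved. We do not remove the triple logarithm from Theorem \ref{main}, and our method does not determine the optimal bounded saving for polynomials of degree at least $3$.

In \S2 we state the general forms of our estimates, and \S3 collects the tools that we need. Steps (1) and (2) occupy \S4 and \S5, and are combined in \S6. The upper bounds stated above are deduced in \S7, and Theorem \ref{sharp} is proved in \S8. In \S9 we treat other algebraic curves. An elimination lemma is proved in the appendix.

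\section{Further results}

Call $F\in\CC[x,y]$ \emph{admissible of type $(d,k)$} if its total degree is at most $d$, its degree in $y$ is $k\ge1$, and
\[ F(0,y)=1\quad\text{identically}. \]
Until the end of \S7, we fix such a polynomial $F$ and a finite, non-empty set $A\subseteq\CC$, and we let $\psi:A\to\CC$ be any function with $F(a,\psi(a))=0$ for all $a\in A$. Note that $0\notin A$. We define $\sA$ and $E_{s,2}(A)$ as before, and we use script letters in the same way for the graphs over subsets of $A$.

\begin{theorem}\label{gen}
There is a constant $C=C(d)$ with the following property. Let $\kappa$ be a natural number, and put $s_0=(2\kappa k^{\kappa})^{C\kappa}$. If $s\ge e^{s_0}$, then
\[ E_{s,2}(A)\ll_{d,s}|A|^{2s-\kappa}. \]
If $A$ has rank at most $r$, then the same estimate holds for all $s\ge s_0$, with an implied constant which also depends on $r$.
\end{theorem}

\begin{theorem}\label{genfew}
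Suppose that $A\subseteq B\subseteq\CC$, where $B$ is finite and $|B+B|\le K|B|$ with $K\ge2$. Then for all $s\ge1$ and $\eta>0$, equation \eqref{one} has at most $K^{C}|B|^{\eta}|A|^s$ solutions in $A$, where $C=C(d,s,\eta)$.
\end{theorem}

Both theorems come from a single inequality. Fix an integer $\ell\ge2$, and write
\[ \Lambda=2\ell k^{2\ell},\qquad \sigma(A)=\max_{\mu}\|\mu^{*\ell}\|_2^{-2/\ell}, \]
where $\mu$ runs over the probability measures on $\sA$, and $\mu^{*\ell}$ is the $\ell$-fold convolution. We have $\sigma(A)\ge1$, and $\sigma(A')\le\sigma(A)$ when $A'\subseteq A$. Informally, $\sigma(A)$ is the size of the largest part of $A$ on which \eqref{sys}, with $s=\ell$, behaves diagonally. For any finite, non-empty set $S$, we also write
\[ p_t(S)=E_t(S)/|S|^{2t}. \]
Observe that $p_t(A)$ involves only the linear equation.

\begin{theorem}\label{key}
Let $0<\delta,\epsilon\le1$. There is a natural number $t\le\Lambda^{O_d(1/\delta\epsilon)}$, depending only on $d,k,\ell,\delta,\epsilon$, such that whenever $A$ has rank at most $r$,
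\[ \sigma(A)\ge e^{-tr}|A|^{1-\delta}p_t(A)^{\epsilon}. \]
\end{theorem}

\section{Preliminaries}

Implied constants are absolute unless a dependence is indicated, and $\EE_{a\in A}$ denotes the average over $A$. Let $f$ be a finitely supported function on a finitely generated abelian group. For a character $\xi$, put $\hat f(\xi)=\sum_zf(z)\xi(z)$, and let $\|f\|_{(s)}$ be the $L^{2s}$ norm of $\hat f$ with respect to Haar probability measure. This norm is non-decreasing in $s$, and
\[ \|f\|_{(s)}^{2s}=\sum_{z_1+\dots+z_s=z_{s+1}+\dots+z_{2s}}f(z_1)\cdots f(z_s)\overline{f(z_{s+1})\cdots f(z_{2s})}. \]
Consequently $\|f\|_{(s)}\le\|g\|_{(s)}$ whenever $|f|\le g$. Moreover $E_s(S)=\|1_S\|_{(s)}^{2s}$, the quantity $p_s(S)$ is non-increasing in $s$, and $\sigma(A)=\max_\mu\|\mu\|_{(\ell)}^{-2}$.

We call disjoint, non-empty sets $A_1,\dots,A_n\subseteq A$ \emph{separated} if no solution of \eqref{sys} with $s=\ell$ has its $2\ell$ variables in $2\ell$ different sets $A_i$. The proof of the next lemma is Chang's argument from \cite{Ch1}.

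\begin{lemma}\label{chang}
If $A_1,\dots,A_n$ are separated, then $\sum_i\sigma(A_i)\le2\ell^2\sigma(A)$.
\end{lemma}

\begin{proof}
Let $\mu_i$ attain $\sigma(A_i)$. Put $\Sigma=\sum_i\sigma(A_i)$, $f_i=\sigma(A_i)\mu_i/\Sigma$ and $\mu=\sum_if_i$. Every solution counted by $\|\mu\|_{(\ell)}^{2\ell}$ has two variables in the same set $A_i$. By H\"older's inequality,
\[ \|\mu\|_{(\ell)}^{2\ell}\le\binom{2\ell}{2}\sum_i\int|\hat f_i|^2|\hat\mu|^{2\ell-2}\le2\ell^2\|\mu\|_{(\ell)}^{2\ell-2}\sum_i\|f_i\|_{(\ell)}^2. \]
The last sum equals $1/\Sigma$, and so $\|\mu\|_{(\ell)}^2\le2\ell^2/\Sigma$.
\end{proof}

\begin{lemma}\label{greedy}
For every $U\ge1$ there is a partition $A=A^\flat\cup A^\sharp$ such that $E_\ell(\sA^\flat)\le(256U^3|A|)^\ell$, and either $A^\sharp$ is empty or $\sigma(A^\sharp)<|A^\sharp|/U$.
\end{lemma}

\begin{proof}
Suppose that $A'\subseteq A$ is non-empty and $\sigma(A')\ge|A'|/U$, and let $\mu$ attain $\sigma(A')$. The set $\sA''$ on which $\mu\ge1/(2|A'|)$ has measure at least $1/2$. As $\|\mu\|_2^2\le\|\mu\|_{(\ell)}^2\le U/|A'|$, we find that
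\[ |A''|\ge|A'|/(4U),\qquad \|1_{\sA''}\|_{(\ell)}\le2|A'|\,\|\mu\|_{(\ell)}\le2(U|A'|)^{1/2}. \]
Starting from $A'=A$, remove such sets $A''$ for as long as possible, and let $A^\flat$ be their union. Then
\[ \|1_{\sA^\flat}\|_{(\ell)}\le2(U|A|)^{1/2}\sum_{j\ge0}\Big(1-\frac1{4U}\Big)^{j/2}\le16U^{3/2}|A|^{1/2}.\qedhere \]
\end{proof}

We quote three results from additive combinatorics. They are Pl\"unnecke's inequality, the Balog--Szemer\'edi--Gowers theorem (for both, see \cite{TV}), and the weak polynomial Freiman--Ruzsa theorem over the integers \cite[Theorem 1.3]{GGMT}. The last of these is stated for subsets of $\mathbb{Z}^n$, and applies here because every finitely generated subgroup of $\CC$ is free abelian.

\begin{lemma}\label{quoted}
Let $B\subseteq\CC$ be finite and non-empty, and let $K\ge2$.
\begin{enumerate}
\item[(a)] If $|B+B|\le K|B|$, then $|tB|\le K^t|B|$ for all $t\ge1$.
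\item[(b)] If $E_2(B)\ge|B|^3/K$, then some $B'\subseteq B$ satisfies $|B'|\ge K^{-O(1)}|B|$ and $|B'+B'|\le K^{O(1)}|B'|$.
\item[(c)] If $|B+B|\le K|B|$, then some $B'\subseteq B$ with $|B'|\ge K^{-O(1)}|B|$ has rank $O(\log K)$.
\end{enumerate}
\end{lemma}

Next we recall the Weil height; see \cite[Chapter 1]{BGu}. For each place $v$ of a number field $\KK$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $n_v=[\KK_v:\Q_v]/[\KK:\Q]$. The weights $n_v$ above any one place of $\Q$ sum to $1$. Put $\iota_v=1$ if $v$ is archimedean, and $\iota_v=0$ otherwise. The height of $\bm u\in\KK^m$ is
\[ h(\bm u)=\sum_vn_v\log\max\{1,|u_1|_v,\dots,|u_m|_v\}, \]
and it does not change when $\KK$ is enlarged. The height of a polynomial is that of its vector of coefficients. We shall use the following standard facts.
\begin{enumerate}
\item[(H1)] $h(\bm u,\bm u')\le h(\bm u)+h(\bm u')$, and $h(u)=h(1/u)=\frac12\sum_vn_v\big|\log|u|_v\big|$ for $u\ne0$.
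\item[(H2)] Suppose that each coordinate of $\bm u'$ is the value at $\bm u$ of an integer polynomial of degree at most $D$, whose coefficients have absolute values summing to at most $e^D$. Then $h(\bm u')\le D(h(\bm u)+1)$.
\item[(H3)] Every root of a non-zero polynomial $f\in\Qb[x]$ has height at most $h(f)+\log2$.
\end{enumerate}

We need a form of Northcott's theorem in which the rank takes the place of the degree.

\begin{lemma}\label{north}
Let $H\ge1$, and let $S\subseteq\KK$ be a finite, non-empty set of rank at most $r$ whose elements have height at most $H$. Then $\log|S|\ll rH$.
\end{lemma}

\begin{proof}
We may suppose that $N=|S|\ge2$. Choose a prime $p$ with $6\cdot2^{12}H\le\log p\ll H$, and pick a place $v\mid p$ at random with probability $n_v$. Let $x,y\in S$ be distinct. Since $h(x)\le H$ and $h(1/(x-y))\le3H$, each of the events
\[ |x|_v>p^{1/2},\qquad |x-y|_v\le p^{-1/2} \]
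has probability at most $2^{-12}$, by Markov's inequality. There are at most $N^2$ such events. Take independent random places $v_1,\dots,v_m$, where $m=\lfloor\frac25\log_2N\rfloor+1$. A given event occurs for at least $m/2$ indices with probability at most $2^m2^{-6m}<N^{-2}$. We may therefore fix the places so that every event occurs for fewer than $m/2$ indices.

There is a set $S'\subseteq S$ with $|S'|\ge N/2^m\ge N^{3/5}/2$ on which $I=\{i:|x|_{v_i}\le p^{1/2}\}$ does not depend on $x$. Note that $|I|>m/2$. Let $\Gamma$ be the additive group generated by $S'$. If $z\in p\Gamma$, then $|z|_{v_i}\le p^{-1/2}$ for all $i\in I$. Hence the elements of $S'$ are distinct modulo $p\Gamma$, and so $|S'|\le p^r$.
\end{proof}

The last lemma of this section is a crude version of effective elimination. We prove it in the appendix.

\begin{lemma}\label{elim}
Let $D\ge2$ and $H\ge1$. Suppose that a family of polynomials in $\Qb[u_1,\dots,u_m]$, each of degree at most $D$ and height at most $H$, has a common zero in $\Qb^m$. Then it has a common zero of height at most $D^{O_m(1)}H$.
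\end{lemma}

\section{Concentration of absolute values}

In this section and the next, $A$ lies in a number field $\KK$. We say that $A$ is \emph{$(\theta,w)$-concentrated} if there are real numbers $m_v$ and $w_v\ge0$, vanishing for all but finitely many $v$, such that $\sum_vn_vw_v\le w$ and such that, for each $v$, at most $\theta|A|$ elements $a\in A$ satisfy
\[ \big|\log|a|_v-m_v\big|>w_v. \]
We call these elements \emph{atypical at $v$}. The property persists when $\KK$ is enlarged. The following lemma does not involve $\psi$. It says that $A$ is concentrated if its additive energy is spread evenly over its subsets.

\begin{lemma}\label{conc}
Let $M_0$ be a sufficiently large absolute constant. Let $0<\theta\le1/8$ and $0<\epsilon\le1$, and let $M\ge\max\{M_0,\theta^{-1/\epsilon}\}$ be an integer. Put $t=M^{25}$ and $\gamma=1/(2t\epsilon)$. Suppose that
\begin{equation}\label{even}
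\|1_{A'}\|_{(t)}\le(|A'|/|A|)^{1-\gamma}\|1_A\|_{(t)}\quad\text{for all }A'\subseteq A.
\end{equation}
Then $A$ is $(\theta,M^4)$-concentrated.
\end{lemma}

\begin{proof}
Our assumptions give $\theta\ge1/M$ and $\gamma\le M^{-24}$. Let $\Gamma$ be the additive group generated by $A$. We work on its dual group, written multiplicatively, and we put $\phi_\chi(\xi)=\phi(\xi\chi)$ for any function $\phi$ and character $\chi$. Let
\[ f=\widehat{1_A},\qquad \phi=|f|^t/\|1_A\|_{(t)}^t,\qquad d\nu=\phi^2\,d\xi. \]
Then $\phi$ is a unit vector in $L^2$, and $\nu$ is a probability measure.

We first claim that
\begin{equation}\label{orth}
\langle\phi,\phi_\chi\rangle\le7M^{-3}\quad\text{whenever}\quad|\EE_{a\in A}\chi(a)|\le1-2M^{-9}.
\end{equation}
Let $A'\subseteq A$ have $q|A|$ elements, and put $g=\widehat{1_{A'}}/f$. Applying \eqref{even} to $A'$ and to its complement, we get
\begin{equation}\label{gbounds}
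\|g\|_{L^{2t}(\nu)}\le q^{1-\gamma},\qquad\|1-g\|_{L^{2t}(\nu)}\le(1-q)^{1-\gamma}.
\end{equation}
We have $x^{1-\gamma}\le x+\gamma$ for $0\le x\le1$, and $|g-q|^2=(1-q)|g|^2+q|1-g|^2-q(1-q)$. Therefore
\[ \|g-q\|_{L^2(\nu)}^2\le(1-q)(q+\gamma)^2+q(1-q+\gamma)^2-q(1-q)\le2\gamma. \]
Every function from $A$ to $[0,1]$ is a convex combination of indicator functions, and $\chi1_A$ is a combination of four such functions with coefficients $\pm1,\pm i$. The Fourier transform of $\chi1_A$ is $f_\chi$, so linearity gives
\[ \|f_\chi/f-\EE_{a\in A}\chi(a)\|_{L^2(\nu)}\le4(2\gamma)^{1/2}\le6M^{-12}. \]
If $\chi$ is as in \eqref{orth}, then the set $\Omega$ on which $|f_\chi|>(1-M^{-9})|f|$ satisfies $\nu(\Omega)^{1/2}\le6M^{-3}$. Using the Cauchy--Schwarz inequality on $\Omega$, we obtain
\[ \langle\phi,\phi_\chi\rangle\le\nu(\Omega)^{1/2}+(1-M^{-9})^t\le7M^{-3}, \]
as claimed.

Now fix a place $v$. Let $R>0$ be the least number for which $A_1=\{a\in A:|a|_v\le R\}$ has at least $\theta|A|/2$ elements. Put $J=M^3$, and define
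\[ L_v=t^3\quad\text{if }v\mid\infty,\qquad L_v=\max_{1\le j\le J}|j|_v^{-1}\quad\text{if }v\nmid\infty. \]
Then $\sum_vn_v\log L_v\le3\log t+J\log J\le M^4$. We take $m_v=\log R$ and $w_v=\log L_v$. Since fewer than $\theta|A|/2$ elements have $|a|_v<R$, it suffices to show that $A_2=\{a\in A:|a|_v>L_vR\}$ has at most $\theta|A|/2$ elements. Suppose otherwise.

Let $\phi'=|\widehat{1_{A_1}}|^t/\|1_{A_1}\|_{(t)}^t$, and let $q$ and $g$ now refer to $A'=A_1$. By \eqref{gbounds},
\[ \|g\|_{L^t(\nu)}\ge1-(1-q)^{1-\gamma}\ge(1-\gamma)q. \]
Together with \eqref{even} and the inequality $1-\gamma\ge4^{-\gamma}$, this gives
\begin{equation}\label{corr}
\langle\phi,\phi'\rangle=\Big(\frac{\|g\|_{L^t(\nu)}\|1_A\|_{(t)}}{\|1_{A_1}\|_{(t)}}\Big)^t\ge\big((1-\gamma)q^{\gamma}\big)^t\ge(\theta/8)^{1/(2\epsilon)}\ge1/M.
\end{equation}

We next construct a random character $\chi$ of $\Gamma$ with two properties.
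\begin{enumerate}
\item[(i)] $|\chi(a)-1|\le t^{-2}$ for all $a\in A_1$.
\item[(ii)] For each $z\in A_2-A_1$, the probability that $\chi(z)$ lies within $1/J$ of any given point is $O(1/J)$.
\end{enumerate}
If $v\nmid\infty$, let $\chi$ be uniformly distributed among the characters which are trivial on the subgroup $\{z\in\Gamma:|z|_v\le R\}$. Every $z\in A_2-A_1$ has order greater than $J$ modulo this subgroup. So $\chi(z)$ is uniformly distributed on a closed subgroup of the circle with more than $J$ elements, and both properties hold. If $v\mid\infty$, embed $\KK$ in $\CC$ by means of $v$, and put $\chi(z)=\exp(i\operatorname{Re}(\zeta z))$, where $\zeta$ is uniformly distributed in the disc $|\zeta|\le1/(t^2R)$. Then (i) is clear. For $z\in A_2-A_1$ we have $|z|\ge t^2R$, so $\operatorname{Re}(\zeta z)$ has a unimodal density bounded by $1$. Its density modulo $2\pi$ is then $O(1)$, which gives (ii).

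Let $\chi'$ be an independent copy of $\chi$. By (ii) and Markov's inequality, with probability $1-O(1/J)$ the character $\omega=\chi'\bar\chi$ satisfies $|\omega(a)-\omega(a')|>1/J$ for at least half of the pairs $(a,a')\in A_2\times A_1$. In that event,
\[ 1-|\EE_{a\in A}\omega(a)|^2=\tfrac12\EE_{a,a'\in A}|\omega(a)-\omega(a')|^2\ge\frac{\theta^2}{16J^2}\ge4M^{-9}, \]
and so \eqref{orth} applies to $\omega$. It follows that
\begin{equation}\label{small}
\|\EE\phi_\chi\|_2^2=\EE\langle\phi,\phi_\omega\rangle\ll M^{-3}.
\end{equation}

On the other hand, (i) implies that $\|(\chi-1)1_{A_1}\|_{(t)}\le t^{-2}\|1_{A_1}\|_{(t)}$. Using H\"older's inequality and the bound $|x^t-y^t|\le t|x-y|(x^{t-1}+y^{t-1})$ for $x,y\ge0$, we deduce that $\|\phi'_\chi-\phi'\|_2\le2/t$. Hence \eqref{corr} gives
\[ \langle\phi_\chi,\phi'\rangle\ge\langle\phi_\chi,\phi'_\chi\rangle-2/t\ge1/(2M) \]
for every outcome $\chi$. Thus $\|\EE\phi_\chi\|_2\ge1/(2M)$, which contradicts \eqref{small} when $M_0$ is large.
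\end{proof}

\section{Auxiliary curves of small height}

We now bring in the curve. Assume that the coefficients of $F$ are algebraic.

\begin{lemma}\label{split}
There is a constant $C_1=C_1(d)\ge1$ with the following property. Suppose that $A$ is $(\theta,w)$-concentrated, where $\theta\le\Lambda^{-C_1}$ and $w\ge1$, and that $|A|\ge\Lambda^{C_1}$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] For some $a_0\in A$, at least half of the elements $a\in A$ satisfy $h(a/a_0)\le4w$.
\item[(b)] There are separated sets $A_1,\dots,A_n\subseteq A$ with
\[ \max_i|A_i|\le\theta|A|,\qquad\sum_i|A_i|\ge\Lambda^{-C_1}|A|. \]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the implied constants depend only on $d$, and $C_1$ is chosen last. Put
\[ \rho(a)=\sum_vn_v\big|\log|a|_v-m_v\big|, \]
and let $a_0\in A$ minimise $\rho$. Replace $A$, $\psi(x)$, $F(x,y)$ and $m_v$ by $A/a_0$, $\psi(a_0x)$, $F(a_0x,y)$ and $m_v-\log|a_0|_v$. This affects neither the hypotheses nor the conclusions, and so we may assume that $a_0=1$. By (H1),
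\begin{equation}\label{rho}
\sum_vn_v|m_v|=\rho(1)\le\rho(a),\qquad h(a)\le\rho(a)\qquad(a\in A).
\end{equation}
Suppose that (a) fails. Then more than half of the elements of $A$ have $\rho(a)>4w$.

We begin by expressing additive relations as conditions on the coefficients of a curve. Write
\[ G(x,y)=1+x\sum_{i+j<d,\ j\le k}u_{ij}x^iy^j=\sum_{j=0}^kg_j(x)y^j, \]
where $\bm u=(u_{ij})$ consists of at most $d^2$ unknowns. One value of $\bm u$ gives $G=F$, and we denote the corresponding polynomial $g_k$ by $f_k$. Let $W(x)$ be the $k\times k$ matrix with $g_k(x)$ on the subdiagonal, with last column $(-g_0(x),\dots,-g_{k-1}(x))^{T}$, and with zeros elsewhere. If $g_k(x)\ne0$, its eigenvalues are the numbers $g_k(x)y$ with $G(x,y)=0$. Let $W_i(x)$ denote $W(x)$ acting on the $i$th factor of a $2\ell$-fold tensor product. Put $e_i=1$ for $i\le\ell$ and $e_i=-1$ for $i>\ell$, and define
\[ R_{\bm x}(\bm u)=\det\Big(\sum_{i=1}^{2\ell}e_i\Big(\prod_{j\ne i}g_k(x_j)\Big)W_i(x_i)\Big),\qquad\bm x=(x_1,\dots,x_{2\ell}). \]
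When no $g_k(x_i)$ vanishes, we have $R_{\bm x}(\bm u)=0$ if and only if there exist $y_1,\dots,y_{2\ell}$ with $G(x_i,y_i)=0$ and $\sum_ie_iy_i=0$. The matrix has order $k^{2\ell}$. Hence $R_{\bm x}(\bm u)$ is an integer polynomial in $(\bm x,\bm u)$ of degree $O(\Lambda)$, and the absolute values of its coefficients sum to at most $\exp(O(\Lambda^2))$.

List the elements of $A$ as $a_1,\dots,a_N$ in non-decreasing order of $\rho$. Let $V_j$ be the $\Qb$-linear span of the polynomials $R_{\bm x}$, where $\bm x$ runs over the solutions of \eqref{sys} with $s=\ell$ whose entries lie in $\{a_1,\dots,a_j\}$ and are not roots of $f_k$. These spaces increase with $j$, and they have dimension $\Lambda^{O(1)}$. Consequently there is an interval $I$ of at least $\Lambda^{-O(1)}N$ indices $j$, all with $\rho(a_j)>4w$, on which $V_j$ is constant. Put $j_0=\min I$ and $H=\rho(a_{j_0})$, so that
\begin{equation}\label{Hlow}
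4\le4w<H\le\rho(a_j)\qquad(j\in I).
\end{equation}

By \eqref{rho}, (H1) and (H2), the space $V_{j_0}$ is spanned by polynomials of height at most $\Lambda^{O(1)}H$. All of them vanish at the coefficient vector of $F$. Choose $i$ so that $u_{ik}$ is non-zero for $F$, and add a new unknown $u'$ together with the equation $u'u_{ik}=1$. Lemma \ref{elim} supplies a solution of height at most $\Lambda^{O(1)}H$. From now on $G$ denotes the corresponding polynomial. Thus $g_k\ne0$ and
\[ h(G)\le\Lambda^{O(1)}H. \]
Let $A^\circ$ consist of those $a_j$, with $j\in I$, which are not roots of $f_kg_k$. Since $V_j$ is constant on $I$, every solution $\bm x$ of \eqref{sys} in $A^\circ$, with $s=\ell$, gives rise to a relation
\begin{equation}\label{lift}
\sum_{i=1}^{2\ell}e_i(x_i,y_i)=0,\qquad G(x_i,y_i)=0\quad(1\le i\le2\ell).
\end{equation}
Enlarge $\KK$ so that it contains the coefficients of $G$ and all the roots of $G(a,y)$ for $a\in A^\circ$.

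We now compare the sizes of points on the new curve. Write $\|(x,y)\|_v=\max\{1,|x|_v,|y|_v\}$, and set
\[ \tau_v=\log\max\{1,\max_{i,j}|u_{ij}|_v\}+\iota_v\log(2\ell d^2)+|m_v|+w_v. \]
By \eqref{rho} and \eqref{Hlow}, we have $\sum_vn_v\tau_v\le\Lambda^{O(1)}H$. If $G(a,y)=0$, then $-1/a=\sum u_{ij}a^iy^j$, and therefore
\begin{equation}\label{pole}
\big|\log|a|_v\big|\le\tau_v+d\log\|(a,y)\|_v.
\end{equation}
Consider the space of pairs $(v,\tau)$ with $\tau>0$, equipped with the measure $n_v\,d\tau$, and write $|\cdot|$ for the measure of a subset. For $a\in A^\circ$, define
\begin{align*}
T(a)&=\{(v,\tau):\tau<\log\|(a,y)\|_v\text{ for some root }y\text{ of }G(a,y)\},\\
D(a)&=\big\{(v,\tau):\tau_v<\tau<\big|\log|a|_v\big|/(3d)\big\}.
\end{align*}
If $(v,\tau)\in D(a)$, then $a$ is atypical at $v$, because $\big|\log|a|_v\big|>|m_v|+w_v$. Moreover, \eqref{pole} shows that
\begin{equation}\label{large}
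\log\|(a,y)\|_v>2\tau\quad\text{for every root }y\text{ of }G(a,y).
\end{equation}
In particular, $D(a)\subseteq T(a)$.

We claim that $D(a)$ is a substantial part of $T(a)$ for many $a$. By (H2), (H3), \eqref{rho} and \eqref{Hlow},
\begin{equation}\label{Tupper}
|T(a)|\le h(a)+\sum_{G(a,y)=0}h(y)\le\Lambda^{O(1)}\rho(a).
\end{equation}
Let $\beta(a)$ be the sum of $n_v\tau_v$ over the places at which $a$ is atypical. At such a place,
\[ \big|\log|a|_v-m_v\big|\le4d\tau_v+3d\max\big\{0,\big|\log|a|_v\big|/(3d)-\tau_v\big\}, \]
while at any other place the left side is at most $w_v$. Summing over $v$ gives
\begin{equation}\label{Dlower}
\rho(a)\le w+4d\beta(a)+3d|D(a)|.
\end{equation}
Since $A$ is concentrated, $\sum_{a\in A}\beta(a)\le\theta N\Lambda^{O(1)}H$. Hence, if $C_1$ is large enough, the set $A^*=\{a\in A^\circ:\beta(a)\le H/(16d)\}$ satisfies
\[ |A^*|\ge|I|-2d-\theta\Lambda^{O(1)}N\ge|I|/2. \]
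For $a\in A^*$, the bounds \eqref{Hlow} and \eqref{Dlower} give $|D(a)|\ge\rho(a)/(6d)>0$. By \eqref{Tupper}, it follows that $|D(a)|/|T(a)|\ge\Lambda^{-O(1)}$.

Finally, choose $\omega_1,\omega_2,\dots$ independently and uniformly from $\bigcup_{a\in A^*}T(a)$. Let $A_i$ be the set of $a\in A^*$ such that $\omega_i\in D(a)$ and $\omega_j\notin T(a)$ for all $j<i$. These sets are disjoint, and a given $a\in A^*$ lies in one of them with probability $|D(a)|/|T(a)|$. We fix an outcome for which $\sum_i|A_i|\ge\Lambda^{-O(1)}N$. All elements of $A_i$ are atypical at the same place, and so $|A_i|\le\theta N$.

It remains to check that the non-empty sets $A_i$ are separated. Suppose that the entries of a solution $\bm x$ lie in $2\ell$ different sets, and take $y_1,\dots,y_{2\ell}$ as in \eqref{lift}. Let $i$ be the least index which occurs, say $x_b\in A_i$, and write $\omega_i=(v,\tau)$. For $j\ne b$ we have $\omega_i\notin T(x_j)$, so that $\log\|(x_j,y_j)\|_v\le\tau$. Then \eqref{lift} gives
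\[ \log\|(x_b,y_b)\|_v\le\tau+\iota_v\log(2\ell)<2\tau, \]
contrary to \eqref{large}. This proves (b).
\end{proof}

\section{Proof of Theorem \ref{key}}

Define the parameters
\[ \theta=\Lambda^{-(C_1+3)/\delta},\qquad M=\big\lceil\max\{M_0,\theta^{-1/\epsilon}\}\big\rceil,\qquad t=M^{25},\qquad\gamma=\frac1{2t\epsilon}. \]
Since $\Lambda\ge4$, we have $\theta\le1/8$ and $t\le\Lambda^{O_d(1/\delta\epsilon)}$.

We first reduce to algebraic numbers. Consider the $\Q$-algebra generated by $A$, by $\psi(A)$ and by the coefficients of $F$. Adjoin the inverses of the non-zero coefficients of $F$, of the non-zero elements of $tA-tA$, and of the non-zero coordinates of the points of $\ell\sA-\ell\sA$. The resulting algebra is finitely generated, so by the Nullstellensatz it has a homomorphism to $\Qb$. This homomorphism preserves $|A|$, $p_t(A)$, $\sigma(A)$ and the admissibility and type of $F$. Being $\Q$-linear, it does not increase the rank. We may therefore assume that all the data lie in a number field.

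For non-empty $A'\subseteq A$, put
\[ \Phi(A')=|A'|^{1-\delta}p_t(A')^{\epsilon}/\sigma(A'). \]
We must show that $\Phi(A)\le e^{tr}$. Passing to a subset which maximises $\Phi$, we may assume that $\Phi(A')\le\Phi(A)$ for all non-empty $A'\subseteq A$. As $\Phi(A)\le|A|$, it now suffices to prove that $|A|\le e^{tr}$. Suppose that this fails. In particular, $|A|\ge\Lambda^{C_1}$.

If $|A'|=q|A|$, then the inequality $\Phi(A')\le\Phi(A)$ can be rewritten as
\begin{equation}\label{max}
\frac{\|1_{A'}\|_{(t)}}{\|1_A\|_{(t)}}\le q^{1-\gamma}\Big(\frac{q^{\delta}\sigma(A')}{\sigma(A)}\Big)^{\gamma}.
\end{equation}
The last factor is at most $1$. Thus \eqref{even} holds, and Lemma \ref{conc} shows that $A$ is $(\theta,M^4)$-concentrated. We apply Lemma \ref{split}. In case (a), Lemma \ref{north} gives $\log|A|\ll M^4r$, because $A/a_0$ has rank at most $r$. This is impossible when $M_0$ is large.

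In case (b), put $q_i=|A_i|/|A|\le\theta$ and $Q=\sum_iq_i\ge\Lambda^{-C_1}$. Apply \eqref{max} to each $A_i$, and apply \eqref{even} to the rest of $A$. The triangle inequality, H\"older's inequality and Lemma \ref{chang} give
\begin{align*}
1&\le(1-Q)^{1-\gamma}+\sum_iq_i^{1-\gamma}\Big(\frac{\theta^{\delta}\sigma(A_i)}{\sigma(A)}\Big)^{\gamma}\\
&\le1-(1-\gamma)Q+Q^{1-\gamma}(2\ell^2\theta^{\delta})^{\gamma}.
\end{align*}
Hence $2\ell^2\theta^\delta\ge(1-\gamma)^{1/\gamma}Q\ge Q/4$. By our choice of $\theta$, this forces $\Lambda^3\le8\ell^2$, which is false since $\Lambda\ge2\ell\ge4$. This contradiction proves Theorem \ref{key}. \qed

\section{Proofs of Theorems \ref{main}, \ref{rational} and \ref{few}}

We start by removing the rank from Theorem \ref{key}.

\begin{lemma}\label{norank}
Let $\ell,\delta,\epsilon$ and $t$ be as in Theorem \ref{key}.
\begin{enumerate}
\item[(a)] If $A\subseteq B$ and $|B+B|\le K|B|$ with $K\ge2$, then
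\[ \sigma(A)\ge K^{-O(t)}|A|^{1-\delta}|B|^{-\epsilon}. \]
\item[(b)] If $s\ge2$ and $p_s(A)\ge1/P$, then
\[ \sigma(A)\ge(2P^{1/\log s})^{-O(t)}|A|^{1-\delta}P^{-\epsilon}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $B'$ be given by Lemma \ref{quoted}(c), and let $V$ be its span over $\Q$. The set $B$ meets at most $|B+B'|/|B'|\le K^{O(1)}$ cosets of $V$. So some $A'\subseteq A$ with $|A'|\ge K^{-O(1)}|A|$ lies in one coset, and has rank $O(\log K)$. By \eqref{cs} and Lemma \ref{quoted}(a), we have $p_t(A')\ge1/|tB|\ge K^{-t}|B|^{-1}$. Now apply Theorem \ref{key} to $A'$.

For (b), we use a standard flattening argument, as in \cite{BGam}. Put $J=\lfloor\log_2s\rfloor$ and $\lambda=8P^{1/(2J)}$. By the pigeonhole principle there is a power of two $j\le s/2$ with $p_{2j}(A)\ge P^{-1/J}p_j(A)$. Let $\mu$ be the uniform probability measure on $A$, let $\nu=\mu^{*j}$, and let $\alpha=\|\nu\|_2^2=p_j(A)\ge1/P$. Then $\|\nu*\nu\|_2\ge8\alpha^{1/2}/\lambda$.

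Let $\nu_1$ and $\nu_2$ be the restrictions of $\nu$ to the sets where $\nu>\lambda\alpha$ and where $\nu<\alpha/\lambda^2$. Put $\nu_3=\nu-\nu_1-\nu_2$, and let $S$ be the support of $\nu_3$. We have $\|\nu_1\|_1\le1/\lambda$ and $\|\nu_2\|_2\le\alpha^{1/2}/\lambda$, so Young's inequality gives
\[ \|\nu_3*\nu_3\|_2\ge\|\nu*\nu\|_2-2\|(\nu_1+\nu_2)*\nu\|_2\ge4\alpha^{1/2}/\lambda. \]
It follows that $|S|^3\ge E_2(S)\ge\lambda^{-6}\alpha^{-3}$, while $|S|\le\lambda^2/\alpha$. By Lemma \ref{quoted}(b), some $S'\subseteq S$ satisfies $|S'+S'|\le\lambda^{O(1)}|S'|$ and $|S'|\ge\lambda^{-O(1)}/\alpha$. In particular, $\nu(S')\ge\lambda^{-O(1)}$. Since $\nu$ is an average of translates of $\mu$, some translate $B$ of $S'$ has $|A\cap B|\ge\lambda^{-O(1)}|A|$. Also $|B|\le\lambda^2P$. We conclude by applying (a) to $A\cap B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Put $N=|A|$, and take $\ell=2\kappa$, $\delta=1/18$ and $\epsilon=1/(18\kappa)$. The number $t$ of Theorem \ref{key} is then at most $(2\kappa k^\kappa)^{O_d(\kappa)}$. By taking $C$ large, we may arrange that $\kappa t/s_0$ is smaller than any prescribed absolute constant. In particular $\ell,t\le s$.

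Apply Lemma \ref{greedy} with $U=C'N^{1/6}$, where $C'$ is large in terms of $d$ and $s$, and also of $r$ for the second assertion. Then
\[ E_s(\sA^\flat)\le N^{2s-2\ell}E_\ell(\sA^\flat)\le(256C'^3)^{\ell}N^{2s-\kappa}. \]
We claim that $E_s(A^\sharp)\le N^{2s-\kappa}$. If not, then $A^\sharp$ is non-empty and $p_s(A^\sharp)\ge N^{-\kappa}$. When $s\ge e^{s_0}$, Lemma \ref{norank}(b) gives
\[ |A^\sharp|/\sigma(A^\sharp)\le2^{O(t)}N^{1/9+O(\kappa t/s_0)}\le U. \]
When $s\ge s_0$ and $A$ has rank at most $r$, we have $p_t(A^\sharp)\ge p_s(A^\sharp)$, and Theorem \ref{key} gives
\[ |A^\sharp|/\sigma(A^\sharp)\le e^{tr}N^{1/9}\le U. \]
Either conclusion contradicts Lemma \ref{greedy}, and the claim follows. Since $E_s(\sA^\sharp)\le E_s(A^\sharp)$, the triangle inequality for $\|\cdot\|_{(s)}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genfew}]
We may assume that $\eta\le1$. Take $\ell=\lceil2s/\eta\rceil$ and $\delta=\epsilon=\eta/(12s)$. By Lemma \ref{norank}(a), there is a number $U=K^{O(t)}|B|^{2\epsilon}$ such that $\sigma(A')\ge|A'|/U$ for every non-empty $A'\subseteq A$. The set $A^\sharp$ of Lemma \ref{greedy} is then empty, and so $E_\ell(\sA)\le(256U^3|A|)^\ell$.

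Let $f(y)$ be the number of $a\in A$ with $\psi(a)=y$, so that \eqref{one} has $\|f\|_{(s)}^{2s}$ solutions. Grouping $\ell$-tuples by their sum and applying the Cauchy--Schwarz inequality, we get
\[ \|f\|_{(\ell)}^{2\ell}\le|\ell A|\,E_\ell(\sA)\le K^\ell|B|\,(256U^3|A|)^\ell. \]
As $\|f\|_{(s)}\le\|f\|_{(\ell)}$, the number of solutions is at most $K^{O(st)}|B|^{s/\ell+6s\epsilon}|A|^s$. Finally, $s/\ell+6s\epsilon\le\eta$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main}, \ref{rational} and \ref{few}]
A rational function which is not a polynomial has a pole in $\CC$. Translate $A$ and the argument of $\psi$ so that this pole is at $0$. This changes neither $|A+A|$ nor the numbers of solutions, and it increases the rank by at most one. Write $\psi=f/g$ in lowest terms, so that $g(0)=0$ and $f(0)\ne0$. Then
\[ F(x,y)=(f(x)-yg(x))/f(0) \]
is admissible of type $(d+1,1)$. Theorem \ref{few} is now the case $B=A$ of Theorem \ref{genfew}.

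When $k=1$, the two conditions on $s$ in Theorem \ref{gen} read
\[ C\kappa\log(2\kappa)\le\log\log s\qquad\text{and}\qquad C\kappa\log(2\kappa)\le\log s. \]
Taking $\kappa$ as large as possible proves Theorems \ref{main} and \ref{rational} when $s$ is large in terms of $d$. For the remaining values of $s$, we decrease $c_d$ and use the trivial bound $E_{s,2}(A)\le|A|^{2s-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{restr}]
Identify $\mathbb{Z}^2$ with $\mathbb{Z}[i]$. As in Corollary \ref{circle}, but using Theorem \ref{rational} with $r=2$, we have $\|1_{S'}\|_{(s)}\ll_s|S'|^{1-\kappa/(2s)}$ for all $S'\subseteq S$, where $\kappa=c\log s/\log\log s<s$. Assume that $\sum|\mathfrak{a}_{\bm n}|^2=1$, so that the $j$th largest coefficient has modulus at most $j^{-1/2}$. The coefficients with $2^i\le j<2^{i+1}$ contribute $O_s(2^{i(s-\kappa)/(2s)})$ to $\|\mathfrak{a}\|_{(s)}$. Summing over $2^i\le|S|$ gives the result.
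\end{proof}

\section{Proof of Theorem \ref{sharp}}

We need number fields of large degree with small discriminant and many primes of small norm. We obtain them by cutting a Golod--Shafarevich tower, following \cite{HMR} and \cite{Sa}.

Let $m=\max\{m_0,\lceil\log s\rceil\}$, where $m_0$ is a large absolute integer, and let $g=\lceil4\sqrt m\,\rceil$. Let $D$ be the product of the first $g$ primes congruent to $1$ modulo $4$, and let $P$ be the product of the next $m$ such primes. Then $\log D\ll\sqrt m\log m$, and so
\begin{equation}\label{DP}
(4D)^2\le2^{m/4},\qquad\log P\ll m\log m.
\end{equation}

Consider the maximal totally real pro-$2$ extension of $\Q$ which is unramified at the primes not dividing $D$. By a theorem of Shafarevich, its Galois group has generator rank $g$ and relation rank at most $g+1$; see \cite[Chapter 11]{Ko}. For each $p\mid P$, add the square of a Frobenius element at $p$ as a relation. Squares lie in the Frattini subgroup, so the quotient still has generator rank $g$, and it has at most $g+1+m\le g^2/4$ relations. By the Golod--Shafarevich theorem \cite[Chapter 7]{Ko}, a finite $2$-group of generator rank $g$ needs more than $g^2/4$ relations. The quotient is therefore infinite. We obtain totally real fields $\KK$ of arbitrarily large degree $n$, in which each $p\mid P$ has at least $n/2$ prime factors. All ramification is tame, and so the discriminant of $\KK$ is at most $D^n$.

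We use two elementary counts in a number field of degree $n$. First, there are at most $X^2\zeta(2)^n\le2^nX^2$ non-zero integral ideals of norm at most $X$. Second, at most $(2X+1)^n$ algebraic integers have all their conjugates bounded by $X$. Indeed, two distinct integers differ by at least $1$ in some embedding, and the bound follows by comparing volumes.

At least $2^{mn/2}$ ideals $\mathfrak{a}$ of $\KK$ divide $(P)$. For each of them, put $Y=D^{1/2}(N\mathfrak{a})^{1/n}$. Minkowski's theorem gives a non-zero $a\in\mathfrak{a}$ with $|a|_v\le Y$ at all $n$ real places. Write $(a)=\mathfrak{a}\mathfrak{b}$. Then $N\mathfrak{b}\le D^{n/2}$, so there are at most $(2D)^n$ possibilities for $\mathfrak{b}$. The non-negative integers $j_v=\lfloor\log(Y/|a|_v)\rfloor$ have sum at most $(n/2)\log D$, so there are at most $(2D)^n$ possibilities for the vector $(j_v)$. By \eqref{DP}, some $2^{mn/4}$ or more of the ideals $\mathfrak{a}$ share the same $\mathfrak{b}$ and the same $(j_v)$. The corresponding elements $a$ are distinct. Fix one of them, $a_0$, and let $A$ be the set of all the ratios $a/a_0$, embedded in $\mathbb{R}$.

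For $x\in A$, both $Px$ and $P/x$ are algebraic integers, and all their conjugates are at most $eP^2$ in modulus. A point of $s\sA$ is determined by the $2d$ power sums $x_1^j+\dots+x_s^j$ with $0<|j|\le d$. After multiplication by $P^{|j|}$, each of these is an algebraic integer whose conjugates are bounded by $s(eP^2)^d$. Therefore
\[ \log|s\sA|\ll_dn(\log s+\log P)\ll nm\log m\ll\log|A|\,\log\log s. \]
Letting $n$ grow proves the first assertion.

For the circle, we work in $\KK(i)$, as in \cite{OAI,ABG}. Its discriminant has modulus at most $(2D)^{2n}$. Thus every ideal class contains an integral ideal of norm at most $(2D)^n$, and the class number is at most $(4D)^{2n}$. Every prime of $\KK$ dividing $P$ splits in $\KK(i)$, so at least $2^{mn/2}$ ideals satisfy $\mathfrak{a}\bar{\mathfrak{a}}=(P)$. At least $2^{mn/4}$ of them lie in a single class. Fix one such ideal $\mathfrak{a}_0$, choose a generator $x$ of each quotient $\mathfrak{a}/\mathfrak{a}_0$, and let $S$ be the set of numbers $z=x/\bar x$. Since $(z)=(\mathfrak{a}/\mathfrak{a}_0)^2$, these numbers are distinct and $P^2z$ is integral. As $\KK$ is totally real, all conjugates of $z$ have modulus $1$. Hence $S$ lies on the unit circle, and
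\[ |sS|\le(2sP^2+1)^{2n}\le|S|^{O(\log\log s)}. \]
This completes the proof of Theorem \ref{sharp}. \qed

\section{Generalisations}

Admissibility has a simple geometric meaning: the curve $F=0$ misses a line. This leads to an affine invariant form of our main result.

\begin{theorem}\label{curves}
Let $\mathcal{C}\subseteq\CC^2$ be an algebraic curve of degree $d$ which contains no line and is disjoint from some line. Then for $s\ge100$, every finite set $S\subseteq\mathcal{C}$ satisfies
\[ E_s(S)\ll_{d,s}|S|^{2s-c_d\sqrt{\log\log s}}. \]
\end{theorem}

\begin{proof}
Invertible affine maps preserve $E_s$, so we may assume that $\mathcal{C}$ misses the line $x=0$. If $F$ defines $\mathcal{C}$, then $F(0,y)$ has no root, and we may scale $F$ so that $F(0,y)=1$. Since $\mathcal{C}$ contains no line, $F$ is admissible of type $(d,k)$ for some $k\le d$, and each vertical line meets $\mathcal{C}$ at most $d$ times. Thus $S$ is a union of at most $d$ graphs $\sA$ of the kind considered in \S2. In Theorem \ref{gen} we have $\log s_0\ll_d\kappa^2$. The result follows from the triangle inequality, with small values of $s$ being treated trivially as before.
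\end{proof}

For example, let $B$ be a binary form which is not a power of a linear form over $\CC$. The Thue curve $B(x,y)=1$ misses two lines which are not parallel, and so Theorem \ref{curves} applies to it. This includes the Fermat curves. The theorem also applies to $x^by^a=1$ for natural numbers $a,b$, and it therefore gives unbounded savings for the system
\[ \sum_{i=1}^s(x_i^a-x_{i+s}^a)=\sum_{i=1}^s(x_i^{-b}-x_{i+s}^{-b})=0. \]

It is natural to ask whether the savings are unbounded, uniformly in the coefficients, on every irreducible curve which has no polynomial parametrisation. We have not proved this. By \eqref{cs}, it would imply that a plane curve of degree $d$ and positive genus has $O_{d,\epsilon}(N^\epsilon)$ integer points in any square of side $N$, as conjectured by Schmidt \cite{Sc}.

\appendix
\section{Proof of Lemma \ref{elim}}

We use induction on $m$, the case $m=0$ being trivial. Choose a basis $f_1,\dots,f_n$ of the span of the family from among its members. Then $n\le(D+1)^m$, and by (H1) the vector of all their coefficients has height at most $nH$. If $n=0$, the origin is a common zero. Otherwise $f_1$ is non-constant, since it is non-zero and has a zero.

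Substitute $u_i+j_iu_m$ for $u_i$ when $i<m$. The coefficient of $u_m^{\deg f_1}$ in $f_1$ becomes a non-zero polynomial of degree at most $D$ in $j_1,\dots,j_{m-1}$. It therefore takes a value $c\ne0$ for some integers $0\le j_i\le D$. By (H2), this substitution and its inverse are harmless for bounds of the shape $D^{O_m(1)}H$. So we may assume that the leading coefficient of $f_1$ in $u_m$ is the constant $c$.

Write $\bm u'=(u_1,\dots,u_{m-1})$, and let $z$ be a new variable. Form the Sylvester resultant, with respect to $u_m$, of $f_1$ and $\sum_jz^jf_j$, regarding the second polynomial as having degree $D$. It equals
\[ c^D\prod_{f_1(\bm u',\xi)=0}\ \sum_{j=1}^nz^jf_j(\bm u',\xi), \]
where the roots $\xi$ are counted with multiplicity. For a given $\bm u'$, this vanishes identically in $z$ exactly when $\bm u'$ extends to a common zero of $f_1,\dots,f_n$.

The resultant is a determinant of order at most $2D$. Hence its coefficients with respect to $z$ are polynomials in $\bm u'$ of degree at most $2D^2$, and by (H2) they have height at most $D^{O_m(1)}H$. They have a common zero, so by the inductive hypothesis they have one, $\bm u'$, of height at most $D^{O_m(1)}H$. Extend it to a common zero $(\bm u',\xi)$ of the original family. Since $\xi$ is a root of the non-zero polynomial $f_1(\bm u',\cdot)$, the required bound follows from (H1), (H2) and (H3). \qed

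\end{document}
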